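\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\HM}{{}_H\mathcal{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\HB}{\mathrm{H}_{\mathrm{B}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\BM}{BM}
\DeclareMathOperator{\Br}{Br}
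\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\BrPic}{BrPic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}
\title[Crossed categories over equivariant Brauer groups]{Braided crossed categories over the equivariant Brauer group of a quasitriangular Hopf algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(H,R)$ be a finite dimensional quasitriangular Hopf algebra over $\CC$. Its equivariant Brauer group $\BM(\CC,H,R)$ is a linear algebraic group, often of positive dimension. We prove that, over a finite cover $G$ of the identity component, the module categories of the Azumaya algebras fit together into one braided $G$-crossed category with neutral component $\HM$. The same holds for every finite braided tensor category. For an arbitrary algebraic group $G$, we show that the last obstruction of Etingof, Nikshych and Ostrik is governed by a class in $\Ho^5(BG,\ZZ)$, which is detected on finite subgroups. As an application we obtain, for every simply connected simple complex group $G$, a ribbon $G$-crossed category extending the representation category of the small quantum group. It yields invariants of tangles carrying an arbitrary flat $G$-connection.
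\end{abstract}

\maketitle

\section*{Introduction}

Let $(H,R)$ be a finite dimensional quasitriangular Hopf algebra over a field $k$, and let $\C=\HM$ be its category of finite dimensional modules. Zhang \cite{zhang} placed the Brauer group of $H$-Azumaya algebras in an exact sequence
\[
1\longrightarrow \Br(k)\longrightarrow \BM(k,H,R)\longrightarrow \mathrm{Gal}^{qc}({}_RH).
\]
Dello and Zhang \cite{DZ} identified the last two terms with the Picard group $\Pic(\C)$ and with the group of braided autoequivalences of the center $\Z(\C)$ that are trivializable on $\C$. From now on $k=\CC$. These two groups are then isomorphic \cite{DN1}, and they are linear algebraic groups \cite{DEN}. When $H$ is not semisimple they often have positive dimension. For the small quantum group $u_q(\g)$, the identity component is the adjoint group of $\g$.

Picard groups were introduced by Etingof, Nikshych and Ostrik \cite{ENO} in order to build larger categories. Given a homomorphism $G\to\Pic(\C)$, choose Azumaya algebras $A_g$ representing it, so that $A_g\ot A_h$ is Morita equivalent to $A_{gh}$. If these equivalences can be chosen coherently, the categories of $A_g$-modules form a braided $G$-crossed category. There are two obstructions, in $\Ho^3(G,I)$ and $\Ho^4(G,\CC^\times)$, where $I$ is the group of invertible objects of $\C$. For finite groups they can be non-zero; see for instance \cite{GV}. For an algebraic group they lie in the cohomology of the underlying \emph{discrete} group. This cohomology is very large already for a torus, and it is not known in general. We ask whether the obstructions nevertheless vanish on the continuous part of the Brauer group.

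For small quantum groups this is an old problem. Turaev \cite{turaev} introduced crossed categories to obtain invariants of links and $3$-manifolds with flat $G$-connections. Quantum groups at roots of unity provide examples over abelian groups \cite{ohtsuki,CGP}. For non-abelian $G$, Kashaev and Reshetikhin \cite{KR} proposed to use modules over the De Concini--Kac algebra. These modules are graded by the Poisson dual group, and the crossing is only birational. Link invariants were obtained in this way for $\mathrm{SL}_2$ in \cite{BGPR}, up to roots of unity, and this ambiguity was removed in \cite{MSR} by adding logarithmic data. For general $G$, Kinnear \cite{kinnear} constructed from the quantum group an invertible four-dimensional theory varying over the character stack. To our knowledge, no braided $G$-crossed category extending $\Rep u_q(\g)$ was known, even for $G=\mathrm{SL}_2(\CC)$.

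Our main result (Theorem \ref{thmmain}) is the following.

\smallskip
\emph{Let $\C$ be a finite braided tensor category over $\CC$, and let $G$ be a connected linear algebraic group with torsion free fundamental group. Then every morphism of algebraic groups $G\to\Pic(\C)$ comes from a braided $G$-crossed category with neutral component $\C$.}
\smallskip

Every connected group has a finite cover of this kind, so the theorem applies to the identity component of every equivariant Brauer group. It follows from a criterion valid for all algebraic groups (Theorem \ref{thmcriterion}): the second obstruction vanishes if and only if a class in $\Ho^5(BG,\ZZ)$ does, and this happens if and only if the obstruction vanishes on every finite subgroup. For $G$ semisimple and simply connected, the extension is unique up to a $3$-cocycle and inherits any ribbon structure of $\C$. In Section \ref{secapp} we apply this to $u_q(\g)$ for every simple $\g$. We show that all the reduced De Concini--Kac algebras occur among the components, and that every finite subgroup of $G$ can be gauged.

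The proof has three steps. First, we choose the Azumaya algebras and their Morita equivalences measurably. This moves the obstructions into Moore's Borel cohomology, which is a familiar home for anomalies of Lie groups in physics \cite{CGLW}. Second, we show that the values of the $4$-cocycle can be taken to be roots of unity. Here we adapt, to infinite groups and non-semisimple categories, the determinant argument of \cite{vafa} and \cite[Section 8]{ENO}. Third, Wigner's theorem \cite{wigner} turns the cocycle into a class on $BG$, which we treat with arguments of Milnor \cite{milnor}. The limits of the method are stated in Remark \ref{remlimits}.

\section{Preliminaries}\label{secprelim}

Throughout, $\C$ is a finite braided tensor category over $\CC$ in the sense of \cite{EGNO}, and $I$ is the finite group of isomorphism classes of its invertible objects. Algebraic groups are complex and linear, and are identified with their groups of complex points. We write $G^\delta$ for $G$ with the discrete topology. A connected algebraic group is generated by divisible subgroups, so it has no proper subgroup of finite index. This will be used several times.

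\subsection{The Brauer group}\label{secbrauer}

A non-zero algebra $A$ in $\C$ is \emph{Azumaya} if the canonical morphisms from $A\ot\overline A$ and $\overline A\ot A$ to the left and right internal endomorphism algebras of $A$ are invertible. Morita classes of Azumaya algebras form the Brauer group $\Br(\C)$ \cite{VZ}, and $\Br(\HM)=\BM(\CC,H,R)$.

If $A$ is Azumaya, then $X\mapsto X\ot A$ is a tensor equivalence from $\C$ to the category of $A$-bimodules. This has three consequences.
\begin{itemize}
\item The algebra $A$ is simple. Hence its category of left modules ${}_A\C$ is an indecomposable exact module category \cite[Theorem 7.1]{CSZ}.
\item The isomorphism classes of invertible bimodules between two Morita equivalent Azumaya algebras form a torsor under $I$.
\item Every automorphism of an invertible bimodule is a scalar.
\end{itemize}
By \cite[Section 3 and Theorem 4.3]{DN1} there are isomorphisms
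\begin{equation}\label{eqtau}
\Br(\C)\cong\Pic(\C)\cong\Aut^{br}(\Z(\C),\C).
\end{equation}
The autoequivalence $\Phi$ attached to $A$ is characterized by a monoidal isomorphism between the left action of $Z\in\Z(\C)$ and the right action of $\Phi(Z)$ on the bimodule category ${}_A\C$. If $\C$ is non-degenerate, then $\Z(\C)\simeq\C\boxtimes\C^{rev}$ and \eqref{eqtau} gives $\Br(\C)\cong\Aut^{br}(\C)$.

We recall the algebraic structure from \cite[Section 3]{DEN}. Write $\Z(\C)$ as the category of modules over a basic algebra $\Lambda'$. Up to isomorphism, a braided autoequivalence is an automorphism of $\Lambda'$ together with a tensor structure. Such pairs form an algebraic group $\mathbb{G}$, and $\Aut^{br}(\Z(\C))$ is the quotient of $\mathbb{G}$ by the image of the unit group of $\Lambda'$. The subgroup \eqref{eqtau} is constructible, hence closed. This makes $\Br(\C)$ an algebraic group.

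\subsection{Crossed extensions}\label{seccrossed}

Let $G$ be any group. A \emph{braided $G$-crossed category} is a tensor category $\G=\bigoplus_{g\in G}\G_g$ with an action $T$ of $G$ such that $T_g(\G_h)=\G_{ghg^{-1}}$, together with coherent isomorphisms $X\ot Y\to T_g(Y)\ot X$ for $X\in\G_g$; see \cite{turaev} and \cite[Section 8.24]{EGNO}. Let $\rho:G\to\Br(\C)$ be a homomorphism. We call $\G$ a \emph{crossed extension over $\rho$} if $\G_1=\C$ as a braided category and the module category $\G_g$ has class $\rho(g)$ for all $g$.

\begin{definition}
A \emph{system} over $\rho$ consists of Azumaya algebras $A_g$ of class $\rho(g)$ and invertible $A_{gh}$-$(A_g\ot A_h)$-bimodules $M_{g,h}$, with $A_1=\one$ and $M_{1,g}=M_{g,1}=A_g$.
\end{definition}

Given a system, put $\G_g={}_{A_g}\C$ and define a product, exact in each variable, by
\[
X\odot Y=M_{g,h}\ot_{A_g\ot A_h}(X\ot Y),\qquad X\in\G_g,\ Y\in\G_h .
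\]
For $X\in\C$ and any $Y$, the braiding of $\C$ gives an isomorphism $X\odot Y\cong Y\odot X$. The two bracketings of a triple product are given by the invertible bimodules
\[
M_{gh,l}\ot_{A_{gh}\ot A_l}(M_{g,h}\ot A_l)\quad\text{and}\quad M_{g,hl}\ot_{A_g\ot A_{hl}}(A_g\ot M_{h,l}).
\]
They differ by an element $o(g,h,l)\in I$. We call the system \emph{associative} if $o=1$. In that case we may choose isomorphisms $a_{g,h,l}$ from the first bimodule to the second, equal to the identity if an index is $1$. They induce natural isomorphisms $a:(X\odot Y)\odot Z\to X\odot(Y\odot Z)$, and there are scalars $\nu(g,h,l,m)$ such that
\begin{equation}\label{eqpent}
(\id\odot a_{Y,Z,W})\,a_{X,Y\odot Z,W}\,(a_{X,Y,Z}\odot\id)=\nu(g,h,l,m)\;a_{X,Y,Z\odot W}\,a_{X\odot Y,Z,W}
\end{equation}
for $X,Y,Z,W$ of degrees $g,h,l,m$.

\begin{proposition}[{\cite[Sections 7, 8]{ENO}, \cite[Sections 2, 8]{DN2}}]\label{propeno}
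With notation as above:
\begin{itemize}
\item[1.] The function $o$ is a $3$-cocycle for the natural action of $G$ on $I$. Twisting the $M_{g,h}$ by a $2$-cochain with values in $I$ changes $o$ by its coboundary. If associative systems exist, their equivalence classes form a torsor under $\Ho^2(G,I)$.
\item[2.] The function $\nu$ is a $4$-cocycle, and rescaling $a$ by a $3$-cochain $\beta$ multiplies $\nu$ by $\delta\beta$.
\item[3.] If $\nu=1$, then $(\G,\odot,a)$ is a crossed extension over $\rho$. Every crossed extension over $\rho$ arises in this way.
\end{itemize}
\end{proposition}

The cited papers take $G$ finite, so that $\G$ is a finite category. The proofs involve only finitely many components at a time and apply to any group. Let us recall where the structure in part 3 comes from. Since the components are invertible, $X\mapsto X\odot-$ and $X\mapsto-\odot X$ identify $\G_g$ with the categories of $\C$-module functors $\G_h\to\G_{gh}$ and $\G_h\to\G_{hg}$. Duals come from the adjoints of these functors. The object $T_g(Y)$ is defined by $X\odot Y\cong T_g(Y)\odot X$, naturally in $X\in\G_g$.

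\subsection{Borel cohomology}

Let $G$ be an algebraic group with its Lie group topology, or a countable discrete group. For a Polish $G$-module $D$, let $\HB^n(G,D)$ be the cohomology of the complex of Borel maps $G^n\to D$ \cite{moore}. It has long exact sequences in $D$. As for ordinary group cohomology, it can be computed with normalized cochains, and we always use these.

\begin{proposition}[{\cite{wigner}, see also \cite[Theorem E]{AM}}]\label{propwigner}
For a countable discrete $G$-module $D$ there are isomorphisms $\HB^n(G,D)\cong\Ho^n(BG,D)$. They are natural in $G$ and $D$ and commute with connecting homomorphisms.
\end{proposition}

The next lemma collects standard facts about $BG$. The arguments for parts 1 and 2 are those of \cite{milnor}.

\begin{lemma}\label{lemtop}
Let $G$ be an algebraic group.
\begin{itemize}
\item[1.] The forgetful map $\HB^4(G,\QQ)\to\Ho^4(G^\delta,\QQ)$ is zero.
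\item[2.] A class in $\Ho^5(BG,\ZZ)$ that vanishes on all finite subgroups is zero.
\item[3.] If $G$ is connected and $\pi_1(G)$ is torsion free, then $\Ho^5(BG,\ZZ)=0$, and $\Ho^3(BG,D)=0$ for every abelian group $D$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $K$ be a maximal compact subgroup and $L$ the reductive quotient of $G$. Then $BK\simeq BG\simeq BL$.

1. Every class in $\Ho_4(G^\delta,\ZZ)$ has a non-zero multiple represented by a closed oriented manifold with a flat $G$-bundle. By Proposition \ref{propwigner}, applied to the holonomy homomorphism, it suffices to show that the rational characteristic classes of this bundle vanish. As $L$ is the complexification of $K$, every class in $\Ho^4(BL,\CC)$ is the Chern--Weil class of an invariant polynomial on the Lie algebra of $L$. Such a class vanishes on flat bundles.

2. Let $N\subset K$ be the normalizer of a maximal torus $S$. The Euler characteristic of $K/N$ is $1$, so $\Ho^5(BK,\ZZ)$ embeds in $\Ho^5(BN,\ZZ)$ by transfer \cite{BG}. The rational cohomology of $BN$ is concentrated in even degrees. Hence $\Ho^5(BN,\ZZ)$ is dual to the torsion subgroup of $\Ho_4(BN,\ZZ)$.

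The class of $N$ in $\Ho^2(N/S,S)$ has finite order, so it comes from a finite subgroup of $S$. Therefore $N$ contains a locally finite group $F_\infty$ that maps onto $N/S$ and meets $S$ in its torsion subgroup $S_{tor}$. The map $BS_{tor}\to BS$ is an isomorphism on homology modulo every prime, and hence so is $BF_\infty\to BN$. The relative homology groups of the latter map are thus torsion free. So every torsion class in $\Ho_4(BN,\ZZ)$ comes from $F_\infty$, and therefore from a finite subgroup.

3. The derived group $K'$ is simply connected. Hence $BK'$ is $3$-connected, with $\Ho_4(BK',\ZZ)$ free and $\Ho_5(BK',\ZZ)$ finite. In particular $\Ho^5(BK',\ZZ)=0$. The base of the fibration $BK'\to BK\to B(K/K')$ is a product of copies of $\CC P^\infty$. Both claims follow from the Serre spectral sequence.
\end{proof}

\section{Azumaya algebras versus crossed extensions}\label{secmain}

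In this section $G$ is an algebraic group and $\rho:G\to\Br(\C)$ is a morphism of algebraic groups.

\subsection{Borel systems}

Write $\C$ as the category of modules over a finite dimensional algebra $\Lambda$. The tensor product is then given by a $\Lambda$-$(\Lambda\ot\Lambda)$-bimodule, and the associator and the braiding by bimodule maps. Once bases are chosen, an object, a morphism, an algebra or a bimodule in $\C$ is a finite list of complex matrices. So is a natural transformation between functors that are right exact in each variable, since it is determined by its value on projective generators. We call such lists \emph{data}. They form a countable disjoint union of real vector spaces.

Call a set of data \emph{definable} if it is a countable union of semialgebraic sets. Definable sets are Borel. They are stable under finite intersections and, by the Tarski--Seidenberg theorem, under projections. Gaussian elimination equips kernels and cokernels with bases that depend semialgebraically on the given matrices. Hence $\ot$, $\ot_A$, duals and $\Hom$ are maps with definable graphs. It follows that a condition is definable whenever it asserts the existence of data satisfying finitely many equations and rank conditions built from these operations. Examples are that an algebra is Azumaya, that a bimodule is invertible, and that two bimodules are isomorphic.

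\begin{lemma}\label{lemselect}
Let $E$ be a definable set of pairs $(x,y)$ and let $p(x,y)=x$. There is a Borel map $s$ on $p(E)$ such that $(x,s(x))\in E$ for all $x\in p(E)$.
\end{lemma}
\begin{proof}
Write $E=\bigcup_nE_n$ with $E_n$ semialgebraic. Each $E_n\to p(E_n)$ has a semialgebraic section \cite[Chapter 6, (1.2)]{vdD}. Use it on the complement of $\bigcup_{m<n}p(E_m)$ in $p(E_n)$.
\end{proof}

We call a system \emph{Borel} if the data $A_g$ and $M_{g,h}$ are Borel functions on $G$ and $G^2$. The action of $G$ on the finite group $I$ is trivial on the identity component, so $I$ is a discrete $G$-module.

\begin{proposition}\label{propborel}
There is a Borel system over $\rho$. If $\Ho^3(BG,I)=0$, there is an associative one. For every associative Borel system, the isomorphisms $a_{g,h,l}$ can be chosen Borel, and then $\nu$ is Borel.
\end{proposition}
\begin{proof}
An Azumaya algebra $A$ has class $\rho(g)$ if and only if there exist an element $\Phi\in\mathbb{G}$ over $\rho(g)$ and a monoidal isomorphism as described after \eqref{eqtau}. This is a definable condition on $(g,A)$, so Lemma \ref{lemselect} gives a Borel family $A_g$. The same lemma gives a Borel map that assigns an invertible $A''$-$(A\ot A')$-bimodule to each triple of Azumaya algebras for which one exists. Evaluating it on $(A_g,A_h,A_{gh})$ gives $M_{g,h}$. The normalization only changes these families on Borel subsets.

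For $z\in I$, the equation $o(g,h,l)=z$ says that two bimodules built from the data are isomorphic. Thus $o$ is a Borel cocycle. If $\Ho^3(BG,I)=0$, then $o$ is the coboundary of a Borel cochain by Proposition \ref{propwigner}. Twisting by this cochain or its inverse gives an associative Borel system.

Finally, choose by Lemma \ref{lemselect} an isomorphism for each pair of isomorphic bimodules. This gives a Borel family $a_{g,h,l}$, and $\nu$ is a ratio of two composites of these.
\end{proof}

\subsection{A determinant argument}

Fix an associative Borel system and Borel isomorphisms $a$. Let $\Gr_g$ be the Grothendieck group of $\G_g$. Then $\Gr=\bigoplus_g\Gr_g$ is an associative ring, whether or not $\nu=1$. Let $\mu\subset\CC^\times$ be the group of all roots of unity. We write $V=\CC^\times/\mu$ additively; it is a $\QQ$-vector space. The class of $\lambda\in\CC^\times$ in $V$ is denoted by $\overline\lambda$.

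For each $g$, choose representatives $U$ of the simple objects of $\G_g$ and projective covers $P_U$. The functor $E_U=\Hom(P_U,-)$ is exact, and $\dim E_U(X)$ is the multiplicity $[X:U]$.

Let $W\in\G_{gh}$ be simple. The functor $(X,Y)\mapsto E_W(X\odot Y)$ is exact in each variable. It therefore extends to an exact functor on $\G_g\boxtimes\G_h$ \cite[Proposition 1.11.2]{EGNO}, which is represented by a projective object. So we may choose natural isomorphisms
\begin{equation}\label{eqJ}
E_W(X\odot Y)\cong\bigoplus_{U,U'}\big(E_U(X)\ot E_{U'}(Y)\big)^{\oplus[U\odot U':W]}.
\end{equation}
By Lemma \ref{lemselect}, the objects $U$ and $P_U$ and the isomorphisms \eqref{eqJ} can all be chosen Borel in $g$ and $h$.

A \emph{volume} on $X\in\G_g$ is a family of non-zero vectors $v_U$ in the lines $\det E_U(X)$, each taken modulo $\mu$. Here $\det$ is the top exterior power, and $\det 0=\CC$. The volumes on $X$ form a torsor under $V\ot\Gr_g$. An isomorphism $\phi$ transports a volume $v$ to a volume $\phi_*v$, and multiplication by a scalar $\lambda$ adds $\overline\lambda\ot[X]$.

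Given an exact sequence $0\to X'\to X\to X''\to0$, volumes $v'$ and $v''$ on the outer terms give a volume $v'v''$ on $X$. Volumes $v$ on $X$ and $w$ on $Y$ give a volume $v\odot w$ on $X\odot Y$, by means of \eqref{eqJ} and the standard isomorphism
\[
\det(E\ot E')\cong(\det E)^{\ot\dim E'}\ot(\det E')^{\ot\dim E}.
\]
All signs are irrelevant, because we work modulo $\mu$. Since \eqref{eqJ} is natural, we have
\begin{align}
(\phi\odot\psi)_*(v\odot w)&=\phi_*v\odot\psi_*w,\label{eqV1}\\
(v'v'')\odot w=(v'\odot w)(v''\odot w),&\qquad v\odot(w'w'')=(v\odot w')(v\odot w''),\label{eqV2}\\
(v+s)\odot(w+t)&=v\odot w+s[Y]+[X]t\label{eqV3}
\end{align}
for $s\in V\ot\Gr_g$ and $t\in V\ot\Gr_h$. In \eqref{eqV3} we use that $V\ot\Gr$ is a $\Gr$-bimodule.

\begin{lemma}\label{lemalpha}
There is a trilinear map $\alpha:\Gr\times\Gr\times\Gr\to V\ot\Gr$, compatible with the grading, such that
\begin{equation}\label{eqalpha}
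a_*\big((u\odot v)\odot w\big)=u\odot(v\odot w)+\alpha([X],[Y],[Z])
\end{equation}
for all volumes $u,v,w$ on homogeneous objects $X,Y,Z$. For $x,y,z,t\in\Gr$ of degrees $g,h,l,m$ it satisfies
\begin{equation}\label{eqhoch}
x\,\alpha(y,z,t)-\alpha(xy,z,t)+\alpha(x,yz,t)-\alpha(x,y,zt)+\alpha(x,y,z)\,t=\overline{\nu(g,h,l,m)}\ot xyzt.
\end{equation}
\end{lemma}
\begin{proof}
Consider the difference of the volumes $a_*((u\odot v)\odot w)$ and $u\odot(v\odot w)$. By \eqref{eqV3}, replacing $u$ by $u+s$ shifts both by $s[Y][Z]$. The same argument applies to $v$ and $w$, so the difference depends only on $X,Y,Z$. By \eqref{eqV2} and the naturality of $a$, it is additive on short exact sequences in each variable. This defines $\alpha$.

Now take volumes on four objects with classes $x,y,z,t$. Transport their left-bracketed product along the two sides of \eqref{eqpent}, and compare with the right-bracketed product. By \eqref{eqV1}, \eqref{eqV3} and \eqref{eqalpha}, the left side contributes
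\[
\alpha(x,y,z)\,t+\alpha(x,yz,t)+x\,\alpha(y,z,t),
\]
and the right side contributes
\[
\alpha(xy,z,t)+\alpha(x,y,zt)+\overline{\nu(g,h,l,m)}\ot xyzt.
\]
Equating the two gives \eqref{eqhoch}.
\end{proof}

To pass from \eqref{eqhoch} to an identity on $G$, we cut $\Gr_\RR=\Gr\ot\RR$ down to one line in each degree.

\begin{lemma}\label{lemidem}
There is a central idempotent $e\in\Gr_\RR$ of degree $1$ with the following property. Put $b_g=e\sum_U[U]$, the sum running over the simple objects of $\G_g$. Then $e(\Gr_g\ot\RR)=\RR b_g$, and $b_gb_h$ is a non-zero multiple of $b_{gh}$.
\end{lemma}
\begin{proof}
Let $r=\sum_U\FPdim(U)[P_U]$ be the regular element of $\C$. It satisfies $xr=\FPdim(x)r$ for $x\in\Gr_1$ \cite[Section 6.1]{EGNO}. Hence $e=r/\FPdim(r)$ is an idempotent, and every simple object of $\C$ occurs in it with positive coefficient. It is central, because $X\odot Y\cong Y\odot X$ for $X\in\C$.

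The module category $\G_g$ is exact and indecomposable. So for any simple $U,U'\in\G_g$, the object $U'$ is a composition factor of $X\odot U$ for some $X\in\C$ \cite[Section 7.6]{EGNO}. Thus $e$ acts on $\Gr_g\ot\RR$ by an idempotent matrix with strictly positive entries. This matrix has rank one by the Perron--Frobenius theorem. Finally, $b_gb_h$ lies in $\RR b_{gh}$, and it is non-zero because $b_g$ and $b_h$ have positive coefficients.
\end{proof}

\begin{proposition}\label{proproots}
There is a Borel cochain $\beta:G^3\to\CC^\times$ such that $\nu\cdot(\delta\beta)^{-1}$ takes its values in $\mu$.
\end{proposition}
\begin{proof}
Extend $\alpha$ to an $\RR$-trilinear map with values in $V\ot_\QQ\Gr_\RR$. By Lemma \ref{lemidem} there are unique elements $\gamma(g,h,l)\in V\ot_\QQ\RR$ with
\[
e\,\alpha(b_g,b_h,b_l)=\gamma(g,h,l)\,b_gb_hb_l .
\]
By trilinearity, this equation remains true when $b_g,b_h,b_l$ are replaced by multiples. Substitute $b_g,b_h,b_l,b_m$ into \eqref{eqhoch} and multiply by $e$. Every term becomes a multiple of the non-zero element $b_gb_hb_lb_m$, and we obtain
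\begin{equation}\label{eqgamma}
\delta\gamma=\overline\nu\ot1 .
\end{equation}

We now write $\gamma$ in terms of Borel functions. For simple objects $U,U',U''$ we have
\[
\alpha([U],[U'],[U''])=\sum_W\overline{\lambda^W_{UU'U''}}\ot[W],
\]
where $\lambda^W_{UU'U''}$ is the determinant of $E_W(a_{U,U',U''})$ in the bases provided by \eqref{eqJ}. These determinants are Borel functions of $(g,h,l)$. Consequently
\[
\gamma(g,h,l)=\sum_j\overline{\lambda_j(g,h,l)}\ot r_j,
\]
where the $\lambda_j$ are the determinants just described. The finitely many real numbers $r_j$ depend only on the tables of multiplicities $[U\odot U':W]$ in the degrees involved. There are countably many possible tables, and each occurs on a Borel subset of $G^3$.

Choose a $\QQ$-linear map $\pi:\RR\to\QQ$ with $\pi(1)=1$. Using the principal branch of the logarithm, put
\[
\beta(g,h,l)=\prod_j\exp\big(\pi(r_j)\log\lambda_j(g,h,l)\big).
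\]
The exponents $\pi(r_j)$ are constant on each of the countably many Borel subsets above, so $\beta$ is Borel. Its class in $V$ is $(\id\ot\pi)(\gamma)$. Hence \eqref{eqgamma} gives $\overline{\delta\beta}=\overline\nu$. Applying the usual normalization to $\beta$ preserves this equation, since $\nu$ is normalized.
\end{proof}

\subsection{The topological obstruction}

Let
\[
\omega\in\HB^5(G,\ZZ)=\Ho^5(BG,\ZZ)
\]
be the image of $[\nu]\in\HB^4(G,\CC^\times)$ under the connecting homomorphism of the exponential sequence $0\to\ZZ\to\CC\to\CC^\times\to1$. By Proposition \ref{propeno}, it does not depend on the Borel choice of $a$.

\begin{theorem}\label{thmcriterion}
Let $G$ be an algebraic group and $\rho:G\to\Br(\C)$ a morphism. For an associative Borel system over $\rho$, the following are equivalent:
\begin{itemize}
\item[1.] the system underlies a crossed extension over $\rho$,
\item[2.] its restriction to each finite subgroup of $G$ underlies a crossed extension,
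\item[3.] $\omega=0$ in $\Ho^5(BG,\ZZ)$.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly 1 implies 2. If 2 holds, then $\nu$ is a coboundary on every finite subgroup. So $\omega$ vanishes on every finite subgroup, and $\omega=0$ by Lemma \ref{lemtop}.2.

Assume 3. By Proposition \ref{proproots}, we may rescale $a$ so that $\nu$ is a Borel cocycle with values in $\mu\cong\QQ/\ZZ$. Then $\omega$ is the image of $[\nu]\in\HB^4(G,\QQ/\ZZ)$ under the connecting homomorphism of $0\to\ZZ\to\QQ\to\QQ/\ZZ\to0$. Since $\omega=0$, the cocycle $\nu$ is cohomologous to $\exp(2\pi ix)$ for a Borel cocycle $x:G^4\to\QQ$. By Lemma \ref{lemtop}.1, $x$ is a coboundary on $G^\delta$. Hence so is $\nu$. A second rescaling of $a$ gives $\nu=1$, and Proposition \ref{propeno} applies.
\end{proof}

\begin{theorem}\label{thmmain}
Let $\C$ be a finite braided tensor category over $\CC$, and let $G$ be a connected algebraic group with torsion free fundamental group. For every morphism $\rho:G\to\Br(\C)$ there is a crossed extension of $\C$ over $\rho$. In particular, there is a crossed extension over a finite cover of the identity component $\Br(\C)^0$.
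\end{theorem}
\begin{proof}
The group $G$ acts trivially on $I$. By Lemma \ref{lemtop}.3, both $\Ho^3(BG,I)$ and $\Ho^5(BG,\ZZ)$ vanish. Proposition \ref{propborel} provides an associative Borel system, and Theorem \ref{thmcriterion} applies to it.

For the last claim, write $\Br(\C)^0=L\ltimes R_u$ with $L$ reductive and $R_u$ unipotent. Let $\widetilde L$ be the product of the connected center of $L$ and the universal cover of its derived group. Then $\widetilde L\ltimes R_u$ is a finite cover with torsion free fundamental group.
\end{proof}

\subsection{Uniqueness and ribbon structures}

Let $G$ be semisimple and simply connected. Then $G^\delta$ is perfect, and $\Ho_2(G^\delta,\ZZ)$ is a sum of copies of the divisible group $K_2(\CC)$ \cite{SW}. It follows that
\begin{equation}\label{eqH2}
\Ho^2(G^\delta,D)=0\ \text{ for finite } D,\qquad \Ho^2(G^\delta,\CC^\times)\ \text{ is torsion free.}
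\end{equation}

A crossed category is \emph{ribbon} if it has a $G$-invariant pivotal structure for which the left and right twists $X\to T_g(X)$, $X\in\G_g$, coincide \cite{TV}.

\begin{proposition}\label{propribbon}
Let $G$ be semisimple and simply connected. The crossed extension $\G$ over $\rho$ is unique up to multiplying its associator by a $3$-cocycle on $G^\delta$. Every ribbon structure of $\C$ extends uniquely to $\G$.
\end{proposition}
\begin{proof}
The first claim follows from Proposition \ref{propeno} and \eqref{eqH2}.

Consider pairs $(\Phi,j)$, where $\Phi$ is a tensor autoequivalence of $\G$ preserving degrees and $j:\id_\C\to\Phi|_\C$ is a monoidal isomorphism. Their isomorphism classes form a group $\mathcal{A}$. Through $j$, the restriction of $\Phi$ to $\G_g$ is an autoequivalence of an invertible bimodule category. It is therefore given by tensoring with an invertible object $z_g$ of $\Z(\C)$. The map $g\mapsto z_g$ is a crossed homomorphism to a finite group, so it is trivial. Thus $\Phi$ is isomorphic to the identity functor, with tensor structure given by a $2$-cocycle on $G^\delta$. This shows that $\mathcal{A}\cong\Ho^2(G^\delta,\CC^\times)$, which is torsion free.

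The double dual functor of $\G$ and the pivotal structure of $\C$ define an element $\xi\in\mathcal{A}$. The tensor category $\G$ has enough projective objects. By Radford's formula for such categories \cite{SS}, the fourth dual is monoidally isomorphic to conjugation by the distinguished invertible object. This object lies in $\C$, and so it lifts to $\Z(\G)$. Hence the fourth dual is monoidally isomorphic to the identity, and $\xi^2=(\id,j')$ for a monoidal automorphism $j'$ of $\id_\C$. These automorphisms form a finite group, since they embed in the group of invertible objects of $\Z(\C)$. Therefore $\xi$ has finite order, and $\xi=1$. This says that the pivotal structure of $\C$ extends to $\G$.

A monoidal automorphism of $\id_\G$ that is trivial on $\C$ is a character of $G^\delta$, and is therefore trivial. So the extension is unique, and $\G$ has only finitely many pivotal structures. The group $G$ permutes them, hence fixes each of them. Finally, the left and right twists satisfy the same balancing identity, so their ratio is a monoidal automorphism of $\id_\G$. It is trivial on $\C$, and hence trivial.
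\end{proof}

\section{Applications to finite quasitriangular Hopf algebras}\label{secapp}

\subsection{A crossed category over $\BM(\CC,H,R)$}

For $\C=\HM$, the group $I$ is the group of characters of $H$, and ${}_A\C$ is the category of finite dimensional modules over the smash product $A\#H$.

\begin{theorem}\label{thmhopf}
Let $(H,R)$ be a finite dimensional quasitriangular Hopf algebra over $\CC$.
\begin{itemize}
\item[1.] There is a finite cover $G$ of $\BM(\CC,H,R)^0$ such that, for $H$-Azumaya algebras $A_g$ representing the images of its elements,
\[
\bigoplus_{g\in G}{}_{A_g\#H}\mathcal{M}
\]
is a braided $G$-crossed category with neutral component $\HM$.
\item[2.] Suppose that the counit is the only character of $H$. Then a closed subgroup of $\BM(\CC,H,R)$ admits a crossed extension if and only if each of its finite subgroups does.
\end{itemize}
\end{theorem}
\begin{proof}
Part 1 is Theorem \ref{thmmain}. In part 2 we have $I=1$. So over any subgroup all systems are associative and equivalent to one another. Now apply Proposition \ref{propborel} and Theorem \ref{thmcriterion}.
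\end{proof}

Taking for $H$ a Drinfeld double, we obtain the same statements for the full Brauer group of any finite dimensional Hopf algebra.

The infinite extension also has a consequence for finite groups, where the obstructions do not vanish for reasons of degree. Recall that a \emph{minimal non-degenerate extension} of a braided category $\mathcal{B}$ is a non-degenerate braided category containing $\mathcal{B}$, in which the centralizer of $\mathcal{B}$ is its M\"uger center. Such an extension need not exist \cite{GV}.

\begin{corollary}\label{corgauge}
Let $\C$ be non-degenerate, let $\G$ be as in Theorem \ref{thmmain}, and let $F\subset G$ be a finite subgroup. The equivariantization
\[
\mathcal{D}=\Big(\bigoplus_{g\in F}\G_g\Big)^F
\]
is a minimal non-degenerate extension of $\C^F$, of Frobenius--Perron dimension $|F|^2\FPdim(\C)$.
\end{corollary}
\begin{proof}
The equivariantization of a braided $F$-crossed category is braided \cite[Section 8.24]{EGNO}. Extension and equivariantization each multiply the dimension by $|F|$. The double braiding of $Y\in\Rep F$ with the degree $g$ part of an object is the action of $g$ on $Y$. Hence the centralizer of $\Rep F$ is $\C^F$, and the non-trivial simple objects of $\Rep F$ are not transparent in $\mathcal{D}$.

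An object that centralizes $\C^F$ centralizes $\Rep F$, so it lies in $\C^F$. Every object of $\C$ is a direct summand of an equivariant one. So the underlying object is transparent in $\C$, and is therefore a multiple of $\one$. Thus the centralizer of $\C^F$ is $\Rep F$. Together with the first paragraph, this shows that $\mathcal{D}$ is non-degenerate and that the extension is minimal.
\end{proof}

\subsection{Small quantum groups}

Let $\g$ be a simple Lie algebra, $G$ the corresponding simply connected group, and $G^{ad}$ the adjoint group. Let $q$ be a root of unity of odd order $\ell$. Assume that $\ell$ is prime to the determinant of the Cartan matrix, and to $3$ in type $G_2$. Then $\C=\Rep u_q(\g)$ is a non-degenerate ribbon category, on which $G$ acts by braided autoequivalences \cite{AG}. By \cite{DEN}, this action defines a morphism
\[
\rho:G\to\Aut^{br}(\C)\cong\Br(\C).
\]
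If $\ell$ is sufficiently large, it induces an isomorphism $G^{ad}\cong\Br(\C)^0$.

\begin{theorem}\label{thmqg}
There is a ribbon braided $G$-crossed category $\G$ over $\rho$ with neutral component $\Rep u_q(\g)$. It is unique up to a $3$-cocycle on $G^\delta$. For every finite subgroup $F\subset G$, the category $(\Rep u_q(\g))^F$ has a minimal non-degenerate extension that is ribbon.
\end{theorem}
\begin{proof}
Combine Theorem \ref{thmmain}, Proposition \ref{propribbon} and Corollary \ref{corgauge}. The equivariantization of a ribbon crossed category is ribbon.
\end{proof}

A ribbon crossed category defines a monoidal functor on framed colored tangles whose complements carry a flat $G$-connection \cite{turaev,TV}. Thus Theorem \ref{thmqg} gives such a functor for every simple $G$. It is defined for all flat connections, and has no indeterminacy once $\G$ is fixed.

We compare $\G$ with the categories used in \cite{KR,BGPR}. The De Concini--Kac algebra $U_q(\g)$ is free of finite rank over a central Hopf subalgebra, whose spectrum is a connected algebraic group $G^*$ \cite{DKP}. Let $U_\chi$ be the quotient of $U_q(\g)$ at the point $\chi\in G^*$, so that $U_1=u_q(\g)$.

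\begin{proposition}\label{propdck}
Suppose that $\rho$ maps onto $\Br(\C)^0$, as it does for large $\ell$. For every $\chi\in G^*$, the $\C$-module category $\Rep U_\chi$ is equivalent to a component of $\G$.
\end{proposition}
\begin{proof}
The sum $\bigoplus_\chi\Rep U_\chi$ is a tensor category, faithfully graded by $G^*$. Its components are therefore invertible $\C$-bimodule categories \cite[Section 6]{ENO}, \cite[Section 8]{DN2}. Using \cite{DN1}, we get a homomorphism of abstract groups
\[
G^*\to\BrPic(\C)\cong\Aut^{br}(\C\boxtimes\C^{rev}).
\]
Since $G^*$ has no proper subgroup of finite index, it fixes the isomorphism class of every simple object. We have $\mathrm{Ext}^1_\C(\one,\one)=0$ \cite[Section 4.4]{EGNO}. By the K\"unneth formula, the two factors of $\C\boxtimes\C^{rev}$ are then Serre subcategories, so $G^*$ preserves them. Thus $G^*$ maps to $\Aut^{br}(\C)\times\Aut^{br}(\C)$, and in fact to the identity component of this group.

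The elements of $\Br(\C)$ correspond to the pairs $(1,\phi)$. The regular bimodule category, with its right action twisted by a braided autoequivalence, corresponds to a diagonal pair. Every pair in the identity component is the product of a pair $(1,\phi)$, with $\phi\in\Aut^{br}(\C)^0$, and a diagonal pair. Twisting the right action does not change the underlying left module category. Hence $\Rep U_\chi$ represents an element of $\Br(\C)^0$.
\end{proof}

\begin{remark}\label{remlimits}
For simple and simply connected $G$, the remaining choice of associator can be narrowed down. By \cite[Theorem A]{AM} and van Est's theorem, $\HB^n(G,\CC)$ is the cohomology of the compact form of $G$ in degree $n$. It is $\CC$ for $n=3$ and zero for $n=4$. The exponential sequence then gives $\HB^4(G,\CC^\times)=0$. So in this case Proposition \ref{proproots} can be bypassed, and the associator can be chosen Borel. For a fixed system, the Borel associators modulo Borel coboundaries form a torsor under $\HB^3(G,\CC^\times)$, which is an extension of $\Ho^4(BG,\ZZ)=\ZZ$ by $\CC$. These are the two parameters of complex Chern--Simons theory.

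Several questions remain. Our proof uses the topology of $\CC$, and says nothing about positive characteristic. It gives no formula for the associator, and we do not claim that the associator can be chosen algebraic in $g$, $h$ and $l$. We have not determined which element of $G$ corresponds to a given $\chi$ in Proposition \ref{propdck}, nor compared our tangle invariants with those of \cite{BGPR,MSR}. We expect that $\G$ also gives invariants of closed $3$-manifolds with flat $G$-connections, but this is not proved here.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AG} S.~Arkhipov and D.~Gaitsgory, \emph{Another realization of the category of modules over the small quantum group}, Adv. Math. \textbf{173} (2003), 114--143.

\bibitem{AM} T.~Austin and C.C.~Moore, \emph{Continuity properties of measurable group cohomology}, Math. Ann. \textbf{356} (2013), 885--937.

\bibitem{BG} J.C.~Becker and D.H.~Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975), 1--12.

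\bibitem{BGPR} C.~Blanchet, N.~Geer, B.~Patureau-Mirand, and N.~Reshetikhin, \emph{Holonomy braidings, biquandles and quantum invariants of links with $SL_2(\CC)$ flat connections}, Selecta Math. \textbf{26} (2020), Paper 19.

\bibitem{CGLW} X.~Chen, Z.-C.~Gu, Z.-X.~Liu, and X.-G.~Wen, \emph{Symmetry protected topological orders and the group cohomology of their symmetry group}, Phys. Rev. B \textbf{87} (2013), 155114.

\bibitem{CGP} F.~Costantino, N.~Geer, and B.~Patureau-Mirand, \emph{Quantum invariants of $3$-manifolds via link surgery presentations and non-semi-simple categories}, J. Topol. \textbf{7} (2014), 1005--1053.

\bibitem{CSZ} K.~Coulembier, M.~Stroi\'nski, and T.~Zorman, \emph{Simple algebras and exact module categories}, arXiv:2501.06629.

\bibitem{DEN} A.~Davydov, P.~Etingof, and D.~Nikshych, \emph{Autoequivalences of tensor categories attached to quantum groups at roots of $1$}, Lie Groups, Geometry, and Representation Theory, Progr. Math. \textbf{326} (2018), 109--136.

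\bibitem{DN1} A.~Davydov and D.~Nikshych, \emph{The Picard crossed module of a braided tensor category}, Algebra Number Theory \textbf{7} (2013), 1365--1403.

\bibitem{DN2} \bysame, \emph{Braided Picard groups and graded extensions of braided tensor categories}, Selecta Math. \textbf{27} (2021), Paper 65.

\bibitem{DKP} C.~De Concini, V.G.~Kac, and C.~Procesi, \emph{Quantum coadjoint action}, J. Amer. Math. Soc. \textbf{5} (1992), 151--189.

\bibitem{DZ} J.~Dello and Y.H.~Zhang, \emph{Braided autoequivalences and the equivariant Brauer group of a quasitriangular Hopf algebra}, arXiv preprint, 2014.

\bibitem{vdD} L.~van den Dries, Tame Topology and O-minimal Structures, Cambridge University Press, 1998.

\bibitem{vafa} P.~Etingof, \emph{On Vafa's theorem for tensor categories}, Math. Res. Lett. \textbf{9} (2002), 651--657.

\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, and V.~Ostrik, Tensor Categories, American Mathematical Society, 2015.

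\bibitem{ENO} P.~Etingof, D.~Nikshych, and V.~Ostrik, \emph{Fusion categories and homotopy theory}, Quantum Topol. \textbf{1} (2010), 209--273.

\bibitem{GV} C.~Galindo and C.F.~Venegas-Ram\'irez, \emph{Categorical fermionic actions and minimal modular extensions}, arXiv:1712.07097.

\bibitem{KR} R.~Kashaev and N.~Reshetikhin, \emph{Invariants of tangles with flat connections in their complements}, Proc. Sympos. Pure Math. \textbf{73} (2005), 151--172.

\bibitem{kinnear} P.~Kinnear, \emph{Non-semisimple Crane--Yetter theory varying over the character stack}, arXiv preprint, 2024.

\bibitem{MSR} C.~McPhail-Snyder and N.~Reshetikhin, \emph{A quantization of the $SL_2(\CC)$ Chern--Simons invariant of tangle exteriors}, arXiv preprint, 2025.

\bibitem{milnor} J.~Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. \textbf{58} (1983), 72--85.

\bibitem{moore} C.C.~Moore, \emph{Group extensions and cohomology for locally compact groups. III}, Trans. Amer. Math. Soc. \textbf{221} (1976), 1--33.

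\bibitem{ohtsuki} T.~Ohtsuki, \emph{Colored ribbon Hopf algebras and universal invariants of framed links}, J. Knot Theory Ramifications \textbf{2} (1993), 211--232.

\bibitem{SW} C.-H.~Sah and J.B.~Wagoner, \emph{Second homology of Lie groups made discrete}, Comm. Algebra \textbf{5} (1977), 611--642.

\bibitem{SS} T.~Shibata and K.~Shimizu, \emph{Nakayama functors for coalgebras and their applications to Frobenius tensor categories}, Adv. Math. \textbf{419} (2023), 108960.

\bibitem{turaev} V.~Turaev, Homotopy Quantum Field Theory, European Mathematical Society, 2010.

\bibitem{TV} V.~Turaev and A.~Virelizier, \emph{On $3$-dimensional homotopy quantum field theory II: The surgery approach}, Internat. J. Math. \textbf{25} (2014), 1450027.

\bibitem{VZ} F.~Van Oystaeyen and Y.H.~Zhang, \emph{The Brauer group of a braided monoidal category}, J. Algebra \textbf{202} (1998), 96--128.

\bibitem{wigner} D.~Wigner, \emph{Algebraic cohomology of topological groups}, Trans. Amer. Math. Soc. \textbf{178} (1973), 83--93.

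\bibitem{zhang} Y.H.~Zhang, \emph{An exact sequence for the Brauer group of a finite quantum group}, J. Algebra \textbf{272} (2004), 321--378.

\end{thebibliography}
\end{document}
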